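# Polynomial spectral curves as stability conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Points of the higher rank Hitchin base are expected to define Bridgeland stability conditions on a 3-Calabi–Yau category, with the periods of the spectral curve as central charge. We prove this in every rank for all smooth spectral curves $y^n+x^k+(\text{lower terms})=0$. The main tool is a Hartogs extension theorem for holomorphic families of stability conditions on an arbitrary triangulated category. It reduces the problem to a single pencil of curves.

## 1. Introduction

Bridgeland and Smith [BS] identified quadratic differentials, that is, spectral curves of rank two, with stability conditions on 3-Calabi–Yau (CY3) categories; see also [Ik, Ha]. In higher rank the categories were constructed by Goncharov [Go], Abrikosov [Ab], Smith [Sm] and Christ [Ch]. Following Gaiotto–Moore–Neitzke [GMN], one expects every smooth spectral curve to define a stability condition on them. This expectation is stated in [Go, §1.3], [Sm, §4.3] and [HKS, §1].

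The rank two proof uses the trajectories of a quadratic differential. Their higher rank analogues, spectral networks, are poorly understood, and the known results concern special curves.

- Wu [Wu] constructed stability conditions for the curves $y^3=\varphi(x)$ when the zeros of $\varphi$ are almost on a line. He conjectured that the construction extends to all $\varphi$ with simple zeros.
- Haiden, Katzarkov and Simpson [HKS] matched spectral networks with semistable objects for one stability condition on $D^b(A_5\otimes A_2)$.
- Kidwai and Tahar [KT] analysed the spectral networks of polynomial cubic differentials of degree at most three, and of the $T_3$ differential.
- Aravena, Liu and Tevelev [ALT] constructed Gepner stability conditions on hypersurface categories. These are analogous to the single curve $x^k+y^n=1$ below.

To my knowledge, no earlier result covers a whole Hitchin base in arbitrary rank.

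### The category

Fix $n,k\ge3$. Number the vertices of the diagrams $A_{k-1}$ and $A_{n-1}$ consecutively from $1$. Orient every edge $e$ from its odd end $se$ to its even end $te$. Let $Q$ be the quiver with vertices $(p,q)$, for $1\le p<k$ and $1\le q<n$, and arrows
$$\mathsf x_{e,q}:(se,q)\to(te,q),\qquad \mathsf y_{p,f}:(p,sf)\to(p,tf),\qquad \mathsf r_{e,f}:(te,tf)\to(se,sf).$$
Give it the potential
$$W=\sum_{e,f}\mathsf r_{e,f}\,(\mathsf y_{te,f}\,\mathsf x_{e,sf}-\mathsf x_{e,tf}\,\mathsf y_{se,f}).$$

Let $\mathcal D$ be the finite-dimensional derived category of the complete Ginzburg algebra of $(Q,W)$ over a field of characteristic zero [KY]. It is CY3. Its standard heart $\mathcal A$ consists of the nilpotent representations of $Q$ satisfying $\partial W=0$. The simple objects $S_v$ are spherical, and $\dim\operatorname{Ext}^1(S_u,S_v)$ is the number of arrows $u\to v$. Let $G$ be the group generated by the spherical twists $T_v$ in the $S_v$.

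By [Se, FU], $\mathcal D$ is the category generated by vanishing cycles in the Fukaya category of the threefold $uv=x^k+y^n-1$. Like the threefolds of [Sm], this one is fibred in $A_{n-1}$-surfaces. We do not use this interpretation.

### Results

Put $F_0=x^k+y^n$ and give $x^py^q$ the weight $p/k+q/n$. The Hitchin base is
$$B=\{F_0+\text{terms of weight}<1\}.$$
Let $B^\circ\subset B$ be the locus where $\Sigma_F=\{F=0\}\subset\mathbb C^2$ is smooth. Over the universal cover $\widetilde{B^\circ}$, the Gauss–Manin connection identifies all the lattices $H_1(\Sigma_F,\mathbb Z)$. Our stability conditions always have the support property with respect to the full Grothendieck group.

**Theorem A.** *There are an isomorphism $K(\mathcal D)\cong H_1(\Sigma_F,\mathbb Z)$ and a holomorphic map*
$$\sigma:\widetilde{B^\circ}\to\operatorname{Stab}(\mathcal D)$$
*such that $\sigma(F)$ has central charge $Z(\gamma)=\oint_\gamma y\,dx$. For each deck transformation $g$ there is $\Phi_g\in G$, lifting the monodromy of $g$ on homology, with $\sigma\circ g=\Phi_g\circ\sigma$.*

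The case $n=3$ contains all monic polynomial cubic differentials of degree $k$ with simple zeros, the locus in Wu's conjecture.

In general $\dim B<\dim\operatorname{Stab}(\mathcal D)$. The next theorem supplies the missing directions. Let $\mathbb B\subset\mathbb C^2$ be the closed unit ball. Let $N$ be a sufficiently small ball about $F_0$ in the miniversal deformation
$$F_0+\sum_{p\le k-2,\ q\le n-2}t_{pq}x^py^q,$$
and let $N^\circ\subset N$ be the locus where $\Sigma_F\cap\mathbb B$ is smooth.

**Theorem B.** *Theorem A also holds for the curves $\Sigma_F\cap\mathbb B$ over $N^\circ$. The resulting map $\widetilde{N^\circ}\to\operatorname{Stab}(\mathcal D)$ is a local biholomorphism. If $E$ is $\sigma(F)$-semistable and $D_E$ is a 2-chain in $\mathbb B$ whose boundary represents $[E]$, then for every polynomial $h$*
$$\Big|\int_{D_E}h\,dx\wedge dy\Big|\le \sup_{\mathbb B}|h|\cdot|Z(E)|.\tag{1}$$

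Inequality (1) is the calibration inequality that a special Lagrangian representative of $E$ would give. It is Kontsevich and Soibelman's motivation for the support property [KS]. Here it holds uniformly up to the discriminant.

**Scope.** The base curve is $\mathbb C$, with one irregular singularity at infinity. The punctured closed surfaces of [Sm] are not treated. Nor do we prove that $\sigma$ is injective, or describe the stable objects by spectral networks.

**Method.** Section 3 shows that the logarithm of the best constant in the support property is plurisubharmonic, and deduces a Hartogs theorem. It then suffices to treat one pencil. We use the Chebyshev pencil, familiar from Gusein-Zade's work on real morsifications (see [AGV]). We lift it by combining quiver hearts with a Bogomolov inequality, as Bayer and Macrì [BM] did for local $\mathbb P^2$. The inequality is modelled on the classical one for $\mathbb P^1\times\mathbb P^1$ and on Liu's for products with a curve [Li].

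## 2. Standard facts

We write $\sigma=(Z,\mathcal P)$ for a stability condition, and $m_\sigma(E)$ for the sum of $|Z|$ over the Harder–Narasimhan (HN) factors of $E$.

**(S1)** [Ba, Theorem 1.2]. Suppose a quadratic form is nonnegative on $\sigma$-semistable classes. Then any path of central charges starting at $Z$, on all of whose kernels the form is negative definite, lifts to a path in $\operatorname{Stab}$ starting at $\sigma$.

**(S2)** [Br, BM]. The space $\operatorname{Stab}$ is Hausdorff, and $\sigma\mapsto Z$ is a local homeomorphism. The functions $\log m_\sigma(E)$, for $E\neq0$, are equicontinuous in $\sigma$. Semistable objects have finite filtrations by stable objects of the same phase. Stability of a given object is an open condition.

**(S3)** [Br]. Let $\mathcal H$ be a finite-length heart with finitely many simples. If $Z$ maps the simples into $\mathbb R_{>0}e^{i\pi(\phi,\phi+1]}$, there is a unique stability condition with central charge $Z$ and $\mathcal P((\phi,\phi+1])=\mathcal H$. Up to an even shift it is independent of $\phi$ and continuous in $Z$. In families we always choose the shift continuously.

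**(S4)** [KY], [BS, §7]. Put $n_{uv}=\#(u\to v)-\#(v\to u)$, so that $[T_vS_u]=[S_u]-n_{uv}[S_v]$. Let $J$ be a set of pairwise non-adjacent vertices. Iterated simple tilts give finite-length hearts $\mathcal A_m$, for $m\in\mathbb Z^J$, with $\mathcal A_0=\mathcal A$ and $\mathcal A_{m+2e_v}=T_v\mathcal A_m$. The simples of $\mathcal A_m$ are
$$S_v[-m_v]\quad(v\in J),\qquad \Big(\prod_{v\in J}T_v^{\,l_v}\Big)S_u\quad(u\notin J),$$
where $l_v=\lceil m_v/2\rceil$ if $v\to u$, and $l_v=\lfloor m_v/2\rfloor$ otherwise. We call these simples *light* and *heavy* respectively. If $m'-m$ lies in $\{0,1\}^J$ or in $\{0,-1\}^J$, the heavy simples of $\mathcal A_{m'}$ belong to $\mathcal A_m$.

## 3. A Hartogs theorem for stability conditions

In this section $\mathcal D$ is any triangulated category whose Grothendieck group is a lattice, and $G$ is any group of autoequivalences.

A *period family* on a complex manifold $X$ consists of:

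- a local system $\Gamma$ of lattices;
- a holomorphic section $Z$ of $\operatorname{Hom}(\Gamma,\mathbb C)$;
- a continuous family of norms $\|\cdot\|_x$ on $\Gamma_x\otimes\mathbb R$, such that $\log\|\gamma\|_x$ is plurisubharmonic for every nonzero flat local section $\gamma$.

Consider triples $(x,\theta,\sigma)$, where $\theta:K(\mathcal D)\cong\Gamma_x$ and $\sigma$ has central charge $Z_x\circ\theta$. Let $\mathcal E$ be the space of $G$-orbits of such triples.

By (S2), each triple extends uniquely over a small ball about $x$. Two extensions over the same ball that differ by $\Phi\in G$ at one point differ by $\Phi$ everywhere. Hence $\mathcal E$ is Hausdorff, $\mathcal E\to X$ is a local homeomorphism, and the space of triples is a covering of $\mathcal E$. In particular, a continuous section of $\mathcal E$ gives an equivariant holomorphic map from the universal cover of $X$ to $\operatorname{Stab}(\mathcal D)$, as in Theorem A.

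We use three elementary properties of lifts to $\mathcal E$ without further comment.

- Two lifts of a map from a connected space agree if they agree at one point.
- If a homotopy has a continuous initial lift and each of its paths lifts, the resulting lift is continuous.
- A lift of a map from a compact space extends to small deformations of the map.

Define a function on $\mathcal E$ by
$$\psi(x,\theta,\sigma)=\log\sup_{E\ \text{semistable}}\frac{\|\theta[E]\|_x}{|Z(E)|}.$$
By the triangle inequality, it suffices to take the supremum over stable objects.

**Lemma 1.** *The function $\psi$ is continuous. Fix a Riemannian metric on $X$. For every compact $K\subset X$ and every $C$ there is $r>0$ such that each point of $\mathcal E$ over $x\in K$ with $\psi\le C$ lies on a section over the $r$-ball about $x$.*

*Proof.* The triangle inequality gives $e^\psi=\sup_{E\ne0}\|\theta[E]\|_x/m_\sigma(E)$, so continuity follows from (S2).

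Cover $K$ by finitely many trivializations of $\Gamma$, with Euclidean norms $|\cdot|$. If $\psi\le C$, then $C_1^2|Z_x(\gamma)|^2-|\gamma|^2\ge0$ on semistable classes, with $C_1$ depending only on $C$ and $K$. This form is negative definite on $\ker Z'$ whenever $\|Z'-Z_x\|<1/C_1$. Apply (S1). ∎

**Lemma 2.** *The function $\psi$ is subharmonic along any continuous lift of a holomorphic curve in $X$.*

*Proof.* Work on a closed disc with coordinate $\zeta$, on which the lift is represented by stability conditions $\sigma(\zeta)$. Let $h$ be continuous, harmonic inside, and at least $\psi$ on the boundary. We must show that $\psi\le h$.

Let $Y$ be the set of pairs $(\zeta,\gamma)$ such that $\gamma$ is the class of a $\sigma(\zeta)$-semistable object. Since $\psi$ is bounded, $|Z_\zeta(\gamma)|\ge c_1|\gamma|\ge c_2>0$ on $Y$.

The set $Y$ is closed. Indeed, let $E_j$ have class $\gamma$ and be semistable at $\zeta_j\to\zeta$. The HN factors of $E_j$ at $\zeta$ have bounded total mass, so their classes lie in a fixed finite set. Their phases lie in an interval whose length tends to zero. Thus for large $j$ there is only one factor.

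For $\epsilon>0$ define a function on $Y$ by
$$\Psi(\zeta,\gamma)=\log\|\gamma\|_\zeta-(1+\epsilon)\log|Z_\zeta(\gamma)|-h(\zeta)+\epsilon|\zeta|^2 .$$
It tends to $-\infty$ uniformly as $|\gamma|\to\infty$. So it attains its maximum, say at $(\zeta_0,[E])$ with $E$ semistable.

The object $E$ is stable. Otherwise one of its stable factors would have at least as large a ratio $\|\gamma\|/|Z(\gamma)|$ and a smaller $|Z(\gamma)|$, hence a larger $\Psi$. Therefore $(\zeta,[E])\in Y$ for all $\zeta$ near $\zeta_0$. Since $\Psi(\cdot,[E])$ is strictly subharmonic there, $\zeta_0$ lies on the boundary. It follows that $\Psi\le\epsilon(\max|\zeta|^2-\log c_2)$ on $Y$. Let $\epsilon\to0$. ∎

**Lemma 3 (continuity principle).** *Let $K$ be a compact connected surface with nonempty boundary, and let $f:[0,1]\times K\to X$ be continuous. Suppose that for each $\tau>0$ the map $f_\tau$ is holomorphic for some complex structure on the interior of $K$. Then every lift of $f$ over $(\{0\}\times K)\cup([0,1]\times\partial K)$ extends over $[0,1]\times K$, without increasing the maximum of $\psi$.*

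*Proof.* Let $C$ be the maximum of $\psi$ on the given lift. Suppose the lift has been extended over $[0,\tau]\times K$. Lemma 2 and the maximum principle give $\psi\le C$ there. By Lemma 1 the lift extends for a further time independent of $\tau$. ∎

**Theorem 4.** *Let $T$ be a connected complex manifold and $\mathbb D$ a closed disc. Let $\delta(t,c)$ be a monic polynomial in $c$, holomorphic in $t\in T$, with all roots in the interior of $\mathbb D$. Consider a period family on a neighbourhood of $X=\{\delta\ne0\}\subset T\times\mathbb D$.*

*Let $T_0\subset T$ be open and nonempty. Suppose $\mathcal E$ has a section over*
$$(T\times\partial\mathbb D)\ \cup\ \big(X\cap(T_0\times\mathbb D)\big),$$
*with $\psi$ bounded on the second set. Then the section extends over $X$, and*
$$\psi(t,c)\le\max_{\partial\mathbb D}\psi(t,\cdot).\tag{2}$$

*Proof.* Call $t$ *good* if the section over $\{t\}\times\partial\mathbb D$ extends over the punctured disc $X_t$ with $\psi$ bounded. Isolated singularities of bounded subharmonic functions are removable, so (2) holds for good $t$. Extensions are unique, and depend continuously on $t$ by path lifting. It suffices to show that every $t$ is good.

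*The good set is closed.* Let $t_j\to t$ with $t_j$ good, and let $K\subset X_t$ be a compact connected set containing $\partial\mathbb D$. By (2) and Lemma 1, for large $j$ the section over $\{t_j\}\times K$ continues to $\{t\}\times K$. The result is independent of $j$, and satisfies (2) by continuity of $\psi$. Now exhaust $X_t$ by such sets $K$.

Let $T'\subset T$ be the connected dense open set where $\delta$ has the maximal number of distinct roots. Let $t_*\in T'$ lie in the closure of the interior of the good set. We claim that a neighbourhood of $t_*$ is good. This implies that $T'$ is good, and hence that $T$ is.

Near $t_*$ the distinct roots are holomorphic functions $c_j(t)$. Fix a small $\rho>0$. Since $t_*$ is good, its section over the complement of the discs $|c-c_j(t)|<\rho$ extends to all $t$ in a ball $T_1$ about $t_*$. The ball $T_1$ contains an open set of good points.

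Given $t_1\in T_1$, choose a holomorphic disc $t(w)$ in $T_1$, defined for $|w|\le1$, such that $t(w)$ is good for $|w|\le\epsilon$ and $t_1=t(w_1)$ with $\epsilon<|w_1|<1$. Near the $j$th root use the coordinate $\zeta=(c-c_j(t(w)))/\rho$. We have a lift over
$$\{|\zeta|=1\}\ \cup\ \{|w|=\epsilon,\ 0<|\zeta|\le1\},$$
and $\psi\le C$ on it for some $C$, by (2).

For an integer $m\ge1$ and $|\xi|=1$, consider the annuli
$$\{\zeta=\xi(w/\tau)^m,\ \epsilon\le|w|\le\tau\},\qquad \tau\in[\epsilon,1].$$
Their boundaries lie in the set above, and the first annulus is just a circle. By Lemma 3 they all lift, with $\psi\le C$.

At $w=w_1$, as $\tau$ runs from $|w_1|$ to $1$, the annuli trace a radial segment from $|\zeta|=1$ to $|\zeta|=|w_1|^m$. Since $\xi$ and $m$ are arbitrary, every radius of the punctured $\zeta$-disc over $t_1$ lifts with $\psi\le C$. This holds for each $j$, so $t_1$ is good. ∎

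## 4. A Bogomolov inequality

Return to the category of Section 1. The vertex $v=(p,q)$ has *type* $((-1)^p,(-1)^q)$ and *weight*
$$w_v=4\sin(\pi p/k)\sin(\pi q/n).$$
The types $+-$ and $-+$ are called *mixed*.

Let $d(E)$ be the real $2\times2$ matrix with entries $d_{\varepsilon\varepsilon'}=\sum w_v\dim E_v$, the sum being over vertices of type $\varepsilon\varepsilon'$. Extend $d$ linearly to $K(\mathcal D)\otimes\mathbb R$. A complex $2\times2$ matrix $z=(z_{++},z_{+-},z_{-+},z_{--})$ defines a central charge $Z_z=\sum z_{\varepsilon\varepsilon'}d_{\varepsilon\varepsilon'}$. We use two open sets of such matrices.

- $\Theta$ is the set of $z$ whose entries lie in a common open half-plane bounded by a line through $0$. For $z\in\Theta$, let $\sigma_{\mathcal A}(z)$ be the stability condition given by (S3).
- $\Omega$ is the set of $z$ such that $\det d>0$ for every nonzero real matrix $d$ with $\sum z_{\varepsilon\varepsilon'}d_{\varepsilon\varepsilon'}=0$.

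The set $\Omega$ is invariant under real-linear automorphisms of $\mathbb C$. It is also invariant under $z\mapsto g_1zg_2^{\mathsf T}$ for real matrices with $\det g_1\det g_2>0$. Directly from the definition,
$$(-P,-iU,-iV,R)\in\Omega\qquad\text{if }P,U,V,R>0.\tag{3}$$

Call a stability condition with central charge $Z_z$, $z\in\Omega$, *free* if every path in $\Omega$ starting at $z$ lifts to $\operatorname{Stab}(\mathcal D)$ starting at that stability condition. Freeness is preserved along such lifts.

**Proposition 5.** *For $z_*=(1-2i,\,2,\,2,\,1+2i)$, the stability condition $\sigma_{\mathcal A}(z_*)$ is free.*

*Proof.* Put $z_r=(1-2i,r,r,1+2i)$. We first show that
$$\det d(E)\le0\quad\text{for every }\sigma_{\mathcal A}(z_1)\text{-semistable }E\in\mathcal A.\tag{4}$$

*Step 1: a filtration of the rows.* For a representation $M$ of our $A_{k-1}$ quiver, let $d_+$ and $d_-$ be the sums of $\sin(\pi p/k)\dim M_p$ over even and odd $p$. Define its slope to be $d_-/(d_++d_-)$.

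The indecomposables form the columns $l=0,\dots,k-1$ of the Auslander–Reiten quiver. Nonzero maps do not decrease $l$, and the translation $\tau$ lowers $l$ by $2$. In column $l$, the vector $(d_+,d_-)$ is a positive multiple of $(\sin\frac{(l+1)\pi}k,\sin\frac{l\pi}k)$. This is immediate for the projectives, where $l=0,1$, and follows in general from the mesh relations. So the slope increases strictly with $l$.

Consequently the sum $M_{\ge t}$ of the indecomposable summands of slope at least $t$ is functorial in $M$. The formula $\operatorname{Ext}^1(X,Y)\cong\operatorname{Hom}(Y,\tau X)^*$ gives
$$\operatorname{Ext}^1(M/M_{\ge t},\,M'_{\ge t})=0\quad\text{for all }M,M'.\tag{5}$$

*Step 2: the filtration is by subobjects.* An object $E\in\mathcal A$ has rows $E^q$, which are representations of $A_{k-1}$. We claim that $E_t=\bigoplus_q(E^q)_{\ge t}$ is a subobject of $E$. The relations $\partial W/\partial\mathsf r=0$ make the $\mathsf y$-arrows morphisms of rows, so these arrows preserve $E_t$.

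Fix an edge $f$, and put $M=E^{sf}$ and $M'=E^{tf}$. The relations $\partial W/\partial\mathsf y_{p,f}=0$ say that the functional $(\varphi_e)\mapsto\sum_e\operatorname{tr}(\mathsf r_{e,f}\varphi_e)$ kills the image of the standard map
$$\bigoplus_p\operatorname{Hom}(M_p,M'_p)\to\bigoplus_e\operatorname{Hom}(M_{se},M'_{te}).$$
The cokernel of this map is $\operatorname{Ext}^1(M,M')$, so $(\mathsf r_{e,f})_e\in\operatorname{Ext}^1(M,M')^*$. The induced maps from $M'_{\ge t}$ to $M/M_{\ge t}$ likewise form an element of the dual of (5). They therefore vanish, which proves the claim.

*Step 3: the inequality.* Let $m$ be the sum of the entries of $d$, and put
$$\mu_1=\frac{d_{-+}+d_{--}}m,\qquad \mu_2=\frac{d_{+-}+d_{--}}m.$$
Then $Z_{z_1}=m\,\big(1+2i(\mu_1+\mu_2-1)\big)$. By construction $\mu_1(E_t)\ge\mu_1(E)$ whenever $E_t\neq0$. If $E$ is semistable, it follows that $\mu_2(E_t)\le\mu_2(E)$.

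Write $m^{\rm odd}$ and $m^{\rm ev}$ for the contributions to $m$ of the rows with $q$ odd and $q$ even. The last inequality reads
$$m^{\rm odd}(E_t)\,m^{\rm ev}(E)\le m^{\rm ev}(E_t)\,m^{\rm odd}(E).$$
Integrating over $t\in[0,1]$ gives
$$d_{--}(d_{++}+d_{-+})\le d_{-+}(d_{+-}+d_{--}),$$
which is (4).

*Step 4: deformation.* On the kernel of $Z_{z_r}$ we have $d_{++}=d_{--}$ and $d_{+-}+d_{-+}=-2d_{++}/r$. Hence
$$\det d=(1-r^{-2})\,d_{++}^2+\tfrac14(d_{+-}-d_{-+})^2 .$$
So $z_r\in\Omega$ for $r>1$, and $\det d\ge0$ on $\ker Z_{z_1}$.

Take a path in $\Omega$ starting at $z_*=z_2$, and precede it by the segment from $z_1$ to $z_2$. Call the resulting central charges $Z^\tau$, for $0\le\tau\le1$. By the support property, there is a quadratic form $q_0$ which is nonnegative on $\sigma_{\mathcal A}(z_1)$-semistable classes and negative definite on $\ker Z^0$.

On the compact set $\{(\tau,\gamma):|\gamma|=1,\ Z^\tau(\gamma)=0\}$ we have $\det d(\gamma)\ge0$. Equality forces $\tau=0$ or $d(\gamma)=0$, and in either case $q_0(\gamma)<0$. Thus for small $\epsilon>0$ the form $\epsilon q_0-\det d$ is negative definite on every $\ker Z^\tau$. By (4) it is nonnegative on $\sigma_{\mathcal A}(z_1)$-semistable classes, so (S1) lifts the path. The initial segment lies in $\Theta$, so the lift passes through $\sigma_{\mathcal A}(z_*)$. ∎

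## 5. Periods of the Chebyshev pencil

Let $\mathbb H$ be the upper half-plane. For $0<a\le\frac12$ and $s\in\overline{\mathbb H}$, put
$$\ell^a_+(s)=\sin(a\arccos s),\qquad \ell^a_-(s)=\sin\big(a(\pi-\arccos s)\big).$$
The branch is the usual one on $[-1,1]$, so $\arccos s=-i\operatorname{arccosh}s$ for $s\ge1$.

For $a,b\in(0,\frac12]$ and $c\in\overline{\mathbb H}$, define a matrix $z(c)$ by the integrals along straight segments
$$z_{\varepsilon\varepsilon'}(c)=\int_{\varepsilon}^{c-\varepsilon'}\ell^b_{\varepsilon'}(c-s)\,d\ell^a_\varepsilon(s),\qquad \varepsilon,\varepsilon'=\pm1.$$
The integrands have at worst inverse square root singularities. So $z$ is continuous in $(a,b,c)$, and holomorphic for $c\in\mathbb H$.

Put $\alpha=\cos\pi a$ and $\beta=\cos\pi b$. We need five properties of $z$. All estimates are locally uniform in $(a,b)$.

**(P1) Symmetry.** Since $\ell_{-\varepsilon}(-\bar s)=\overline{\ell_\varepsilon(s)}$, we have $z_{-\varepsilon,-\varepsilon'}(-\bar c)=\overline{z_{\varepsilon\varepsilon'}(c)}$.

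**(P2) Vanishing.** Near $s=\varepsilon$, the function $\ell^a_\varepsilon$ is $a\sqrt{2(1-\varepsilon s)}$ times a holomorphic function equal to $1$ at $\varepsilon$. Hence $z_{\varepsilon\varepsilon'}$ is holomorphic near $c=\varepsilon+\varepsilon'$. With $\kappa=\pi ab/2$,
$$z_{++}=\kappa(2-c)+O((2-c)^2),\qquad z_{\pm\mp}=-i\kappa c+O(c^2).$$

**(P3) Real values.** Let $g_a(s)=\sinh(a\operatorname{arccosh}s)$ for $s\ge1$, and $g_a=0$ for $s\le1$. Let $h_a=\operatorname{Re}\ell^a_-$ for $s\ge-1$, and $h_a=0$ for $s\le-1$. Both functions are strictly increasing on their supports. We have $\ell^a_+=-ig_a$ on $[1,\infty)$ and $\ell^a_-=h_a+i\alpha g_a$ on $[-1,\infty)$.

Define the convolutions
$$P=g_a'*g_b,\qquad U=g_a'*h_b,\qquad V=h_a'*g_b,\qquad R=h_a'*h_b .$$
Then $U,V,R>0$ for $c>0$, while $P=0$ for $c\le2$ and $P>0$ for $c>2$. For real $c>0$,
$$z_{+-}=-iU+\beta P,\qquad z_{-+}=-iV+\alpha P,\qquad z_{--}=R+i(\alpha U+\beta V)-\alpha\beta P.$$
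Moreover $z_{++}=-P$ for $c\ge2$, and $z_{++}>0$ for $0\le c<2$.

**(P4) Behaviour at $c=2$.** The functions
$$z_{+-}+\tfrac{i\beta}{\pi}z_{++}\log(2-c),\qquad z_{-+}+\tfrac{i\alpha}{\pi}z_{++}\log(2-c),\qquad z_{--}+\alpha z_{+-}+\beta z_{-+}$$
extend holomorphically across $c=2$, where $\arg(2-c)\in[-\pi,0]$. Indeed, by (P3) the first two are imaginary and the third is real on both sides of $2$, so Schwarz reflection applies.

**(P5) Behaviour at infinity.** As $c\to\infty$ in $\overline{\mathbb H}$, the matrix $c^{-a-b}z(c)$ converges to a point of $\Omega$.

To see this, note that $(\ell^a_+,\ell^a_-)\sim\frac{(2s)^a}{2i}(1,-e^{-i\pi a})$, and that the derivatives are $O(|s|^{a-1})$ with the corresponding asymptotics. The part of the integral with $|s|\le2$ is $O(|c|^b)$. By dominated convergence, the limit is a nonzero multiple of $(1,-e^{-i\pi a})\otimes(1,-e^{-i\pi b})$. Each factor is the image of $(-i,1)$ under a real matrix of positive determinant. So the limit lies in $\Omega$ by (3).

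### Vanishing cycles

Let $\mathsf T_k$ be the Chebyshev polynomial, with $\mathsf T_k(\cos\vartheta)=\cos k\vartheta$. Consider the pencil
$$\mathsf T_k(x)+\mathsf T_n(y)=c .$$
The function on the left has one nondegenerate critical point $(\cos\frac{\pi p}k,\cos\frac{\pi q}n)$ for each vertex $v=(p,q)$. If $v$ has type $\varepsilon\varepsilon'$, the critical value is $\varepsilon+\varepsilon'$.

For $c\in\mathbb H$, let $\gamma_v$ be the cycle that vanishes at this point along the straight path from $c$. These cycles form a basis of $H_1$. By Gabrielov's description of a sum of functions in separate variables, $|\gamma_u\cdot\gamma_v|=|n_{uv}|$ [AGV, Chapter 2].

**Lemma 6.** *Take $(a,b)=(1/k,1/n)$. The $\gamma_v$ can be oriented so that $\oint_{\gamma_v}y\,dx=w_v\,z_{\varepsilon\varepsilon'}(c)$ for $v$ of type $\varepsilon\varepsilon'$. The counterclockwise Picard–Lefschetz transformation of $\gamma_v$ is then $\gamma_u\mapsto\gamma_u+n_{uv}\gamma_v$.*

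*Proof.* Consider the two roots of $\mathsf T_k(x)=s$ that collide at $\cos\frac{\pi p}k$. They differ by $2\sin(\frac{\pi p}k)\,\ell^a_\varepsilon(s)$, and the same holds for $y$. The cycle $\gamma_v$ is traced by the four points formed from these roots of $\mathsf T_k=s$ and $\mathsf T_n=c-s$, as $s$ runs from $\varepsilon$ to $c-\varepsilon'$. This gives the period.

The Picard–Lefschetz transformation is $\gamma_u\mapsto\gamma_u+m_{uv}\gamma_v$, where $m$ is skew and $|m_{uv}|=|n_{uv}|$. It remains to find the signs.

By (P4), a counterclockwise turn about $c=2$ adds $2\beta z_{++}$, $2\alpha z_{++}$ and $-4\alpha\beta z_{++}$ to $z_{+-}$, $z_{-+}$ and $z_{--}$ respectively. For $u$ of these three types, the weights of its neighbours of type $++$ sum to $2\beta w_u$, $2\alpha w_u$ and $4\alpha\beta w_u$. This forces $m_{uv}=n_{uv}$ for $v$ of type $++$.

By (P1), a counterclockwise turn about $-2$ adds $-2\beta z_{--}$ to $z_{-+}$ and $-2\alpha z_{--}$ to $z_{+-}$. This forces $m_{uv}=n_{uv}$ for $u$ mixed and $v$ of type $--$. Every arrow has now been covered. ∎

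We identify $[S_v]$ with $\gamma_v$. The period map of the pencil is then $c\mapsto Z_{z(c)}$.

## 6. Lifting the upper half-plane

Let $I$ be the segment in the $(a,b)$-plane from $(\frac12,\frac12)$ to $(\frac1k,\frac1n)$. By (P3) we can choose $\theta_1<\pi/2$ such that $0\le\arg z_{--}(2)<\theta_1$ throughout $I$. For small $\rho$ and large $M$, put
$$K=\{c\in\overline{\mathbb H}:\ \rho\le|c|\le M,\ |c\pm2|\ge\rho\}.$$
The points $j_+=2+\rho e^{i\theta_1}$ and $j_-=-\overline{j_+}$ divide $\partial K$ into two closed arcs. The *inner arc* passes through $\pm1$, and the *outer arc* passes through $iM$.

**Lemma 7.** *For all small $\rho$, all large $M$ and all $(a,b)\in I$, the map $z$ sends the inner arc into $\Theta$ and the outer arc into $\Omega$.*

*Proof.* The symmetry (P1) preserves $\Theta$ and $\Omega$, so we may assume $\operatorname{Re}c\ge0$.

*The inner arc.* On $|c|=\rho$, the arguments of $z_{++}$ and $z_{--}$ are $o(1)$ as $\rho\to0$. The mixed entries have argument $\arg c-\pi/2+o(1)$, by (P2).

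On $(0,2)$, the four arguments are $0$, $-\pi/2$, $-\pi/2$ and a number in $[0,\pi/2)$, by (P3).

At $c=2+\rho e^{i\theta}$ with $\theta_1\le\theta\le\pi$, they are within $o(1)$ of $\theta-\pi$, $-\pi/2$, $-\pi/2$ and $\arg z_{--}(2)$.

In each case the arguments span an interval of length less than $\pi$.

*The outer arc.* On $|c|=M$, use (P5). Elsewhere, replace $z$ by
$$\tilde z=\begin{pmatrix}1&0\\ \alpha&1\end{pmatrix}z\begin{pmatrix}1&\beta\\0&1\end{pmatrix},$$
which does not affect membership of $\Omega$. For real $c>2$, (P3) gives $\tilde z=(-P,-iU,-iV,R)$, which lies in $\Omega$.

At $c=2+\rho e^{i\theta}$ with $0\le\theta\le\theta_1$, (P2) and (P4) give
$$\tilde z=\big(-\kappa\rho e^{i\theta}+O(\rho^2),\ \ -iU(2)+o(\rho^{1/2}),\ \ -iV(2)+o(\rho^{1/2}),\ \ R(2)+o(1)\big).$$
Multiply the first row and the first column by $\rho^{-1/2}$, and then multiply all imaginary parts by $\rho^{1/2}$. These operations preserve $\Omega$. As $\rho\to0$ the result converges uniformly to $(-\kappa\cos\theta,-iU(2),-iV(2),R(2))$, which lies in $\Omega$ by (3). ∎

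The definitions of $Z_z$, of $\sigma_{\mathcal H}(z)$ and of freeness make sense for any finite-length heart $\mathcal H$ whose simples are given types and positive weights. We will use the next result for two such hearts.

**Proposition 8.** *Let $(a,b)=(1/k,1/n)$. Suppose $\sigma_{\mathcal H}$ is free at one of the points $z_*$, $z(j_+)$, $z(j_-)$. Then $c\mapsto Z_{z(c)}$ lifts to $\operatorname{Stab}(\mathcal D)$ over $\overline{\mathbb H}\setminus\{0,\pm2\}$. The lift equals $\sigma_{\mathcal H}(z(c))$ on all inner arcs and is free on all outer arcs.*

*Proof.* We deform $(a,b)$ along $I$. For $a=b=\frac12$ we have $\ell_\pm=\sqrt{(1\mp s)/2}$, and so
$$z(c)=\tfrac\pi8\,(2-c,\,-ic,\,-ic,\,2+c).$$
Comparing arguments shows that this lies in $\Theta$ on $K_1=K\setminus\{c\in\mathbb R:|c|>2\}$. On its real kernel,
$$4\det d=(1-4/|c|^2)(d_{++}+d_{--})^2+(d_{+-}-d_{-+})^2 ,$$
so it lies in $\Omega$ on $K_2=K\cap\{|c|>2\}$.

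The set $K_1\cap K_2$ is connected and contains $j_\pm$ and $4i$, and $z(4i)=\frac\pi4z_*$. Together with Lemma 7, this shows that $z_*$ and the points $z(j_\pm)$, for all $(a,b)\in I$, lie in one path component of $\Theta\cap\Omega$. Hence $\sigma_{\mathcal H}$ is free on that whole component.

For $a=b=\frac12$, lift over $K_1$ by $\sigma_{\mathcal H}$. Extend over the simply connected set $K_2$ by freeness. This gives a lift over $K$.

Next, lift over $I\times(\text{inner arc})$ by $\sigma_{\mathcal H}$, and over $I\times(\text{outer arc})$ by freeness, starting from the lift just constructed. The two lifts agree along $I\times\{j_\pm\}$, because they agree at $a=b=\frac12$.

Now apply Lemma 3 with $X=\operatorname{Hom}(K(\mathcal D),\mathbb C)$, a constant norm and the trivial group. It gives a lift over $K$ for $(a,b)=(1/k,1/n)$. The lifts for different $\rho$ and $M$ can be normalized to agree at $c=1$, so they glue. ∎

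By Proposition 5, this applies to $\mathcal H=\mathcal A$. Call the result the *upper lift*.

## 7. Nodal curves and the lower half-plane

### The period family

Let $L$ be the space of polynomials of degree at most $nk$. Choose a small $\eta>0$, put $\mathbb D=\{|c|\le\eta\}$, and then choose a small ball $T\subset L$ about $0$.

For $(t,c)$ in a neighbourhood of $T\times\mathbb D$, the curve $\{F_0+t=c\}$ is transverse to $\partial\mathbb B$. The critical values of $F_0+t$ on $\mathbb B$ lie in the interior of $\mathbb D$ and are the roots of a Weierstrass polynomial $\delta(t,c)$. Over $X=\{\delta\ne0\}$, put
$$\Gamma=H_1(\{F_0+t=c\}\cap\mathbb B,\mathbb Z),\qquad Z(\gamma)=\oint_\gamma y\,dx,\qquad \|\gamma\|=\sup_h\Big|\int_{D_\gamma}h\,dx\wedge dy\Big| .$$
Here $D_\gamma$ is a 2-chain in $\mathbb B$ bounding $\gamma$, and $h$ runs over polynomials with $|h|\le1$ on $\mathbb B$.

The integrals are periods of polynomial 1-forms, so they are holomorphic in $(t,c)$. They are bounded by the area of $D_\gamma$, so they are locally equicontinuous. The Milnor fibre is a closed curve in a Stein ball, so polynomial 1-forms span its first cohomology. Hence $\|\cdot\|$ is a continuous family of norms and $\log\|\gamma\|$ is plurisubharmonic. We have a period family.

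For small $s>0$ put
$$F_s=s\,\mathsf T_k\big(x/(2^{k-1}s)^{1/k}\big)+s\,\mathsf T_n\big(y/(2^{n-1}s)^{1/n}\big).$$
Then $F_s\in B$, and $F_s\to F_0$ as $s\to0$. The curve $F_s=c$ is a rescaling of the Chebyshev curve with parameter $c/s$. The rescaled cycles $\gamma_v$ lie in $\mathbb B$ and form a basis of $\Gamma$. Their periods are multiplied by a positive constant times $s^{1/k+1/n}$. In the rest of this section we suppress the rescaling.

**Lemma 9.** *Each of the three nodal Chebyshev curves has a neighbourhood $O\subset T\times\mathbb D$ with a section of $\mathcal E$ over $O\cap X$. This section agrees with the upper lift, and $\psi$ is bounded on it.*

*Proof.* Let $J$ index the nodes. No two vertices of $J$ are adjacent.

For $v\in J$, the period $\zeta_v=Z(\gamma_v)$ is a unit times $c-c_v(t)$, where $c_v(t)$ is the corresponding critical value. The vanishing thimble has area $O(|\zeta_v|)$, so $\|\gamma_v\|=O(|\zeta_v|)$. Elements of $L$ take arbitrary values at the nodes, so the $\zeta_v$ are part of a coordinate system. Take $O$ to be a small polydisc in these coordinates. Then $O\cap X=\{\prod\zeta_v\neq0\}$.

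Let $u\notin J$. As we approach the nodal curve with all $\arg\zeta_v$ bounded, $\|\gamma_u\|$ stays bounded and $Z(\gamma_u)$ converges. By (P1) and (P3), these limits lie in an open half-plane that also contains $\mathbb R_{>0}$.

Take $c=2-\rho$, $i\rho$ or $-2+\rho$ as base point. There the upper lift is $\sigma_{\mathcal A}$, and by (P2) the $\zeta_v$ are nearly positive real. Rotate all central charges so that the half-plane becomes $\mathbb H$. We may then assume that at the base point $0<\arg\zeta_v<\pi$ and $\mathcal P((0,1])=\mathcal A$.

*Construction.* Work on the part of the universal cover of $O\cap X$ where $0<\arg\zeta_v<3\pi$ for all $v\in J$. Define $m\in\{0,1,2\}^J$ by $m_v\pi<\arg\zeta_v\le(m_v+1)\pi$.

The light simples of $\mathcal A_m$ have arguments in $(0,\pi]$. If $O$ is small, the heavy simples have $\operatorname{Im}Z$ bounded below by a positive constant. So (S3) gives a stability condition with $\mathcal P((0,1])=\mathcal A_m$.

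*Continuity.* Consider a point where $\arg\zeta_v=(m_v+1)\pi$ exactly for $v$ in a subset $J'\subset J$. There $\mathcal P(1)$ consists of direct sums of the $S_v[-m_v]$ with $v\in J'$.

Let $m'$ be the index at a nearby point. By (S4), the heavy simples of $\mathcal A_{m'}$ lie in $\mathcal A_m$. They receive no nonzero map from $\mathcal P(1)$, since each $S_v[-m_v]$ is either a different simple of $\mathcal A_{m'}$ or an object of $\mathcal A_{m'}[1]$. So they lie in $\mathcal P((0,1))$, and remain there under small deformations. The $S_v$ with $v\in J$ remain stable.

Thus the heart of the deformed stability condition contains all simples of $\mathcal A_{m'}$, and therefore equals $\mathcal A_{m'}$. This proves continuity.

*Descent.* Increasing $\arg\zeta_v$ by $2\pi$ replaces the heart by its image under $T_v$. By Lemma 6 it replaces the marking $\theta$ by $\theta\circ[T_v]^{-1}$. The two triples therefore lie in the same $G$-orbit, and we obtain a section over $O\cap X$.

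*The bound.* The ratio $\|E\|/|Z(E)|$ is bounded for light simples. Let $E\in\mathcal A_m$ be any other stable object, with $l$ heavy composition factors, and let $S$ be a light simple.

Since $E$ and $S$ are non-isomorphic stable objects, $\operatorname{Hom}(S,E)=0$ or $\operatorname{Hom}(E,S)=0$. Assume the former; the other case is dual. The function $\dim\operatorname{Hom}(S,-)-\dim\operatorname{Ext}^1(S,-)$ is superadditive on short exact sequences. It equals $1$ on $S$, equals $0$ on the other light simples, and is at least $-1$ on heavy simples. Hence $S$ occurs at most $l$ times in $E$.

It follows that $\|E\|\le C_1l\le C_2\operatorname{Im}Z(E)$, with uniform constants. ∎

**Proposition 10.** *The upper lift extends to a section of $\mathcal E$ over the whole pencil $\mathbb C\setminus\{0,\pm2\}$, agreeing with the three sections of Lemma 9. Over each closed half-plane it is represented by stability conditions that are free for large $|c|$.*

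*Proof.* Use Lemma 9 to continue the upper lift from $2+\rho$ clockwise along the lower half of the circle $|c-2|=\rho$. We arrive at $2-\rho$ with the stability condition
$$\Phi\,\sigma_{\mathcal A}(z(2-\rho)),\qquad \Phi=\prod_{v\text{ of type }++}T_v^{-1}.$$

For $\sigma_{\mathcal A}(z(2-\rho))$, the mixed simples have phase $-\frac12$ and the others have phase in $[0,\frac12)$. Its heart $\mathcal P((-\frac12,\frac12])$ is therefore the tilt $\mathcal A_{(-1,\dots,-1)}$ of (S4), with $J$ the set of mixed vertices. Let $\mathcal A'$ be the image of this heart under $\Phi$. By (S4), its simples $S'_v$ have classes
$$[S'_v]=\begin{cases}\gamma_v& v\text{ of type }++,\\ -\gamma_v-\sum\gamma_u,\ \text{over neighbours }u\text{ of type }++& v\text{ mixed},\\ \gamma_v+\sum\gamma_u,\ \text{over all neighbours }u& v\text{ of type }--.\end{cases}$$
So for $v$ of type $\varepsilon\varepsilon'$ we have $Z_z(S_v')=w_v\hat z_{\varepsilon\varepsilon'}$, where
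$$\hat z=\begin{pmatrix}-1&0\\2\alpha&1\end{pmatrix}z\begin{pmatrix}-1&2\beta\\0&1\end{pmatrix}.$$

Give $S'_v$ the weight $w_v$ and the type opposite to that of $v$, and write $Z'$ for the central charges defined by these data. Then $Z_z=Z'_{z'}$, where $z'_{\varepsilon\varepsilon'}=\hat z_{-\varepsilon,-\varepsilon'}$. The map $z\mapsto z'$ preserves $\Omega$, so freeness means the same for $\mathcal A$ and $\mathcal A'$.

For real $c>2$, (P3) gives $\hat z(c)=\overline{z(c)}$, so $z'(c)=z(-c)$ by (P1). Hence the continuation of the period map through $(2,\infty)$ to the lower half-plane is $c\mapsto Z'_{z(-c)}$.

The point $-j_-$ lies on our lower semicircle. Between $2+\rho$ and $-j_-$ we have $z(-c)\in\Omega$ by Lemma 7, so the continued stability condition stays free. Between $-j_-$ and $2-\rho$ we have $z(-c)\in\Theta$, so it equals $\sigma_{\mathcal A'}(z(-c))$, because it does so at $2-\rho$.

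Thus $\sigma_{\mathcal A'}(z(j_-))$ is free. Proposition 8 with $\mathcal H=\mathcal A'$ now gives a lift over the closed lower half-plane minus $\{0,\pm2\}$, extending the lift on the semicircle.

As sections of $\mathcal E$, the upper and lower lifts agree at $2\pm\rho$, hence on $(0,2)$ and $(2,\infty)$. Both then agree with the section of Lemma 9 near $0$, and hence with each other on $(-2,0)$. The same argument at $-2$ gives agreement on $(-\infty,-2)$. ∎

## 8. Proofs of Theorems A and B

**The section over $X$.** For each small $s>0$, Proposition 10 gives a section over the curves $F_s=c$, $c\in\partial\mathbb D$, and it depends continuously on $s$.

On the upper semicircle its central charge corresponds to a positive constant times $s^{1/k+1/n}z(c/s)$. On the lower semicircle the same holds with $z(-c/s)$ and the heart $\mathcal A'$. By (P5), these paths stay in $\Omega$ up to and including $s=0$. By freeness they lift up to $s=0$. This gives a section over $\{0\}\times\partial\mathbb D$. After shrinking $T$, it extends over $T\times\partial\mathbb D$, with $\psi$ bounded.

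Choose $s>0$ so small that the path from $0$ to $t_s=F_s-F_0$ lies in $T$. Over $t_s$, the boundary section extends to the punctured disc by Proposition 10. It extends to nearby $t$ by Lemma 9 near the three punctures, and by compactness elsewhere. These extensions agree on overlaps, and $\psi$ is bounded on them.

The hypotheses of Theorem 4 are now satisfied. We obtain a section of $\mathcal E$ over all of $X$, on which $e^\psi$ is bounded by a constant $C$.

**Theorem A.** Let $\lambda>0$ act by $\lambda\cdot(x,y)=(\lambda^{1/k}x,\lambda^{1/n}y)$, and on polynomials by $(\lambda\cdot F)(\lambda\cdot(x,y))=\lambda F(x,y)$. This action multiplies periods by $\lambda^{1/k+1/n}$, and contracts $B$ to $F_0$ as $\lambda\to0$.

For $F\in B$ near $F_0$, quasi-homogeneity shows that $\Sigma_F$ is smooth outside $\mathbb B$ and retracts onto $\Sigma_F\cap\mathbb B$. Setting $c=0$ therefore gives a section over the intersection of $B^\circ$ with a small ball about $F_0$.

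By uniqueness of lifts, this section intertwines the action with rescaling of central charges. It therefore extends by rescaling to all of $B^\circ$. As noted in Section 3, such a section gives Theorem A.

**Theorem B.** Restricting the section over $X$ to $N^\circ$ gives the equivariant map. The derivative of $Z(\gamma)$ with respect to $t_{pq}$ is, up to sign,
$$\oint_\gamma \frac{x^py^q\,dx\wedge dy}{dF}.$$
For $F\in N^\circ$, these $(k-1)(n-1)$ Gelfand–Leray forms are a basis of $H^1(\Sigma_F\cap\mathbb B,\mathbb C)$; see [VG] and [AGV, Chapters 12 and 15]. So the map is a local biholomorphism, by (S2).

The bound on $\psi$ gives (1) with an extra factor $C$. To remove it, choose $0<r\le\frac12$ with $4rC\le1$, and choose $\lambda<1$ such that $\lambda\cdot\mathbb B$ lies in the ball of radius $r$.

Shrink $N$ so that the rescalings of each $F\in N$ by factors in $[1,\lambda^{-1}]$ stay in $F_0+T$. The stability condition at $\lambda^{-1}\cdot F$ is then a rescaling of the one at $F$. Applying the bound at $\lambda^{-1}\cdot F$ gives, for $\sigma(F)$-semistable $E$,
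$$\Big|\int_{D_E}h\,dx\wedge dy\Big|\le C\sup_{\lambda\cdot\mathbb B}|h|\cdot|Z(E)|.$$

Suppose $|h|\le1$ on $\mathbb B$. The Schwarz–Pick lemma gives $|h-h(0)|\le4r(1-|h(0)|)$ on $\lambda\cdot\mathbb B$. Applying the last inequality to $h-h(0)$, we get
$$\Big|\int_{D_E}h\,dx\wedge dy\Big|\le\big(|h(0)|+4rC(1-|h(0)|)\big)\,|Z(E)|\le|Z(E)|.$$
This proves (1). ∎

## References

[Ab] E. Abrikosov, *Potentials for moduli spaces of $A_m$-local systems on surfaces*, arXiv:1803.06353.

[ALT] A. Aravena, P. Liu, J. Tevelev, *Gepner stability conditions on hypersurface categories*, arXiv:2611.05350.

[AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of differentiable maps*, Vol. II, Birkhäuser, 1988.

[Ba] A. Bayer, *A short proof of the deformation property of Bridgeland stability conditions*, Math. Ann. 375 (2019).

[BM] A. Bayer, E. Macrì, *The space of stability conditions on the local projective plane*, Duke Math. J. 160 (2011).

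[Br] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).

[BS] T. Bridgeland, I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).

[Ch] M. Christ, *Cluster theory of topological Fukaya categories. Part II: Higher Teichmüller theory*, arXiv:2510.05925.

[FU] M. Futaki, K. Ueda, *Homological mirror symmetry for Brieskorn–Pham singularities*, Selecta Math. 17 (2011).

[GMN] D. Gaiotto, G. Moore, A. Neitzke, *Spectral networks*, arXiv:1204.4824.

[Go] A. Goncharov, *Ideal webs, moduli spaces of local systems, and 3d Calabi–Yau categories*, arXiv:1607.05228.

[Ha] F. Haiden, *3-d Calabi–Yau categories for Teichmüller theory*, Duke Math. J. 173 (2024).

[HKS] F. Haiden, L. Katzarkov, C. Simpson, *Spectral networks and stability conditions for Fukaya categories with coefficients*, arXiv:2112.13623.

[Ik] A. Ikeda, *Stability conditions on $\mathrm{CY}_N$ categories associated to $A_n$-quivers and period maps*, arXiv:1405.5492.

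[KY] B. Keller, D. Yang, *Derived equivalences from mutations of quivers with potential*, Adv. Math. 226 (2011).

[KT] O. Kidwai, G. Tahar, *Spectral networks for polynomial cubic differentials*, arXiv:2507.07971; *Spectral networks, finite webs, and the $T_3$ cubic differential*, arXiv:2610.23752.

[KS] M. Kontsevich, Y. Soibelman, *Stability structures, motivic Donaldson–Thomas invariants and cluster transformations*, arXiv:0811.2435.

[Li] Y. Liu, *Stability conditions on product varieties*, J. Reine Angew. Math. 770 (2021).

[Se] P. Seidel, *Suspending Lefschetz fibrations, with an application to local mirror symmetry*, Comm. Math. Phys. 297 (2010).

[Sm] I. Smith, *Floer theory of higher rank quiver 3-folds*, arXiv:2002.10735.

[VG] A. Varchenko, A. Givental, *Mapping of periods and intersection form*, Funct. Anal. Appl. 16 (1982).

[Wu] D. Wu, *Riemann–Hilbert problems from rank 3 WKB spectral networks*, arXiv:2311.03922.
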